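\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\def\e{\varepsilon}
\def\f{\varphi}
\def\F{{\bf F}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\E{{\bf E}}
\def\CC{\mathcal{C}}
\def\EE{\mathcal{E}}
\def\OO{\mathcal{O}}
\def\RR{\mathcal{R}}
\def\Tr{{\rm Tr}\,}
\def\End{{\rm End}}
\def\Alt{{\rm Alt}}
\def\Sym{{\rm Sym}}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\title{Expansion in products of finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every direct product $G$ of non-abelian finite simple groups has a Cayley graph of degree $O(d(G))$ whose spectral gap is bounded below by an absolute constant. Here $d(G)$ is the least number of generators of $G$. There is no restriction on the types, ranks, number or multiplicities of the factors. For powers of one simple group this is a conjecture of Lubotzky and Shomroni.
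\end{abstract}

\section{Introduction}
\label{sec_intro}

Let $G$ be a finite group and let $S=(s_1,\ldots,s_k)$ be a tuple of its elements. Joining each $g\in G$ to $s_1g,\ldots,s_kg$ gives a $2k$-regular multigraph, the Cayley graph of $S$. We call $S$ {\em $\e$-expanding} if
\begin{equation}
\label{eq_def}
\frac1k\sum_{i=1}^k\|s_i\f-\f\|^2\ge\e\|\f\|^2
\end{equation}
for every vector $\f$ in every unitary representation of $G$ without non-zero invariant vectors. Equivalently, the second largest eigenvalue of the Cayley graph is at most $2k(1-\e/2)$. In that case at least $\e k|X|/2$ edges leave any set $X$ of at most $|G|/2$ vertices; see \cite{HLW,Lub} for background. We say that $G$ is a {\em $(k,\e)$-expander} if it has an $\e$-expanding tuple of length at most $k$. Such a tuple generates $G$, so $k$ is at least the minimal number of generators $d(G)$. This paper shows that for products of simple groups there is essentially no other obstruction.

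For a single factor this is a theorem of Kassabov, Lubotzky and Nikolov \cite{KLN}, which rests on \cite{Ka1,Ka2,Lu2} and was completed for the Suzuki groups by Breuillard, Green and Tao \cite{BGT}:
\begin{equation}
\label{eq_KLN}
\text{every non-abelian finite simple group is a $(k_0,\e_0)$-expander,}
\end{equation}
with absolute constants $k_0$ and $\e_0>0$.

Products with many factors arise as congruence quotients for square-free moduli. Varj\'u \cite{Var}, following Bourgain, Gamburd and Sarnak \cite{BGS}, proved expansion in $SL_n(\OO_K/I)$, $I$ square-free, for the reductions of a fixed Zariski dense set. (For general $n$ and $K$ this used a product theorem that was proved later.) Salehi Golsefidy and Varj\'u \cite{SGV} extended this to perfect groups. The product theorem of \cite{Var} assumes that each factor is repeated a bounded number of times, and the resulting gap depends on the rank and on the field. Sabatini \cite{Sab} reduces expansion in quasirandom groups to their simple quotients; such groups have boundedly many simple quotients. Property (T) for elementary groups over finitely generated rings \cite{Sha,Ka1,EJK} applies to many products of groups of Lie type, but not to groups of rank one.

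Recently Salehi Golsefidy and Li treated the powers of $SL_n(\F_p)$ for $n\ge3$ (see \cite[Theorem 1.3]{LuSh}), and Lubotzky and Shomroni \cite{LuSh} studied powers of simple groups of Lie type. The latter authors conjectured \cite[Conjecture 1.4]{LuSh} that every $d$-generated power of a non-abelian finite simple group is a $(Cd,\e)$-expander, with absolute constants. We prove this, and we allow different simple groups in the same product.

\begin{thm}
\label{thm_main}
There are absolute constants $C$ and $\e>0$ such that the following holds. Let $G$ be a finite perfect group such that $G/Z(G)$ is a direct product of non-abelian simple groups. Let $d\ge1$ be an integer such that no simple group $T$ occurs more than $|T|^d$ times in this product. Then $G$ is a $(Cd,\e)$-expander. In particular, $G$ is a $(Cd(G),\e)$-expander.
\end{thm}

The last sentence follows from the one before it, because $d$ generators of $T^m$ have $m$ distinct projections to $T^d$. Thus the number of generators is optimal up to the constant $C$. The theorem of Alon and Roichman \cite{AR} uses $O(m\log|T|)$ generators for $T^m$, where Theorem \ref{thm_main} uses $O(1+\log m/\log|T|)$. Abelian factors cannot be allowed, as the cyclic groups of prime order show. We record two consequences.

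\begin{cor}
\label{cor_field}
Let $K$ be a number field, let $n\ge2$ and let $I\subset\OO_K$ be a square-free ideal, prime to $6$ if $n=2$. Then $SL_n(\OO_K/I)$ is a $(k,\e)$-expander with $k\le C(1+n^{-2}\log[K:\Q])$, where $C$ and $\e>0$ are absolute.
\end{cor}

\begin{cor}
\label{cor_prof}
Let $G$ be a Cartesian product of non-abelian finite simple groups that is topologically generated by $d$ elements. Then some tuple of at most $Cd$ elements of $G$ satisfies (\ref{eq_def}) for all $\f\in L^2(G)$ of integral zero, where $C$ and $\e>0$ are absolute. Consequently the Haar integral is the only mean on $L^\infty(G)$ that is invariant under these elements.
\end{cor}

Corollary \ref{cor_prof} applies, for instance, to the product of all non-abelian finite simple groups. We stress that we choose the generators. We prove nothing about arbitrary generating sets, and the uniform expansion problem for those (see \cite{BeBr} and \cite[Question 1.5]{LuSh}) is not settled here. The proof uses (\ref{eq_KLN}) and the classification of finite simple groups.

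We now fix notation. From here on, simple groups are finite and non-abelian. Implied constants in $\ll$ and $O(\cdot)$ are absolute unless stated otherwise, as are $c>0$ and $C$, whose values may change from line to line. For a finite set $\Omega$, we write $T^\Omega$ for the group of functions $\Omega\to T$ and $\Delta\cong T$ for the subgroup of constant functions.

Given a vector $\f$ in a unitary representation, put $\delta(g)=\|g\f-\f\|$. Then $\delta(gh)\le\delta(g)+\delta(h)$ and $\delta(g^{-1})=\delta(g)$. For a tuple or a subgroup $S$, let $\EE(S)$ be the average of $\delta(s)^2$ over $s\in S$. If $P_H$ is the orthogonal projection to the invariant vectors of a subgroup $H$, then
\begin{equation}
\label{eq_energy}
\EE(H)=2\|\f-P_H\f\|^2\qquad\text{and}\qquad\delta(h)^2\le2\EE(H)\quad\text{for }h\in H.
\end{equation}
If $S$ is $\e$-expanding in $H$, then $\EE(H)\le2\EE(S)/\e$.

The following facts will be used without comment. It suffices to check (\ref{eq_def}) in non-trivial irreducible representations, and in such a representation a normal subgroup that acts non-trivially has no invariant vector. Quotients of $(k,\e)$-expanders are $(k,\e)$-expanders. By repeating its entries, an $\e$-expanding tuple can be given any larger length at the cost of halving $\e$. Hence a product of two $(k,\e)$-expanders is a $(2k,\e/4)$-expander. Finally, every group $G$ is a $(|G|,2)$-expander.

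The main step in the proof of Theorem \ref{thm_main} is the case of a power.

\begin{thm}
\label{thm_power}
If $T$ is a simple group, $d\ge1$ and $m\le|T|^d$, then $T^m$ is a $(Cd,c)$-expander.
\end{thm}

Enlarging $m$ in stages would lose a constant factor in the gap at each stage. We avoid this by indexing the factors of $T^m$ by the words of an error correcting code. In section \ref{sec_amp} we show, with an absolute constant, that a vector is almost fixed by $V^m$, where $V<T$ is a suitable abelian subgroup, as soon as it is almost fixed by the constants and by certain subgroups attached to the individual symbols of the code.

In section \ref{sec_simple} we construct these subgroups. The point is that each generator has to carry $\gg\log|T|$ bits of the codeword. For classical groups of large rank we store the bits in a matrix, and for alternating groups in a permutation. For groups of rank one we need a separate input. Let $\RR$ be the class of simple groups $PSL_2(q)$ and $Sz(q)$, and put
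\[
\nu(PSL_2(q))=q,\qquad\nu(Sz(q))=q^{1/2},
\]
so that $\nu(T)\le|T|\le\nu(T)^{10}$. In section \ref{sec_sparse} we prove the following.

\begin{thm}
\label{thm_sparse}
There is an absolute constant $\nu_0$ with the following property. Let $G=T_1\times\cdots\times T_n$, where $T_j\in\RR$ and $\nu(T_j)\ge\nu_0$ for all $j$. Suppose that for every $x>0$ at most $x^{2/3}$ indices $j$ satisfy $\nu(T_j)\le x$. Then $G$ is a $(C,c)$-expander.
\end{thm}

The powers of different simple groups are put together in section \ref{sec_proof}.

Several ideas are borrowed. Studying a spectral measure on the dual of an abelian subgroup, and sorting characters by the lowest degree in which they are non-trivial, comes from the proofs of relative property (T) by Burger \cite{Bur}, Shalom \cite{Sha} and Kassabov \cite{Ka1}. Those proofs play ping-pong with elementary matrices. We average over whole finite subgroups instead, and this is why groups as small as $\Sym(3)$ or $\Alt(4)$ can be used. The link between codes and expanding generators is classical for abelian groups \cite{AR}. Passing to subgroups of type $SL_2$ follows \cite{KLN}. Section \ref{sec_sparse} combines the trace method, as in \cite{SaX,BG}, with a use of independence in the spirit of the matrix Chernoff bound \cite{AW}.

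\section{Sparse products of groups of rank one}
\label{sec_sparse}

This section contains the proof of Theorem \ref{thm_sparse}. The generators will be random.

\begin{lem}
\label{lem_word}
Let $T\in\RR$, let $\chi$ be a non-trivial irreducible character of $T$ and let $w$ be a non-trivial reduced word of length at most $l$ in two letters. If $a,b\in T$ are independent and uniformly distributed, then
\[
|\E\,\chi(w(a,b))|\ll\big(l\,\nu(T)^{-1}+\nu(T)^{-1/2}\big)\chi(1).
\]
\end{lem}

\begin{proof}
The probability that $w(a,b)=1$ is $O(l/\nu(T))$. This is the Schwartz--Zippel estimate \cite[Proposition 5.4]{BGGT}, applied to a polynomial of degree $O(l)$ that vanishes when $w$ is central; see also \cite{GHSSV} for $PSL_2$ and \cite{BGT} for $Sz$. The polynomial can be chosen not to vanish identically, because the ambient algebraic group contains free subgroups over a large field.

For $g\ne1$ we use that $|\chi(g)|^2$ is at most the order of the centralizer of $g$. In $PSL_2(q)$ this order is at most $q+1$, and $\chi(1)\ge(q-1)/2$. In $Sz(q)$ it is at most $q^2$, and $\chi(1)\ge(q-1)\sqrt{q/2}$, see \cite{Suz}. In both cases $|\chi(g)|\ll q^{-1/2}\chi(1)$.
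\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sparse}]
Fix a non-trivial irreducible representation $\pi=\bigotimes_j\pi_j$ of $G$. Let $B$ be the set of $j$ for which $\pi_j$ is non-trivial, and put $G_B=\prod_{j\in B}T_j$ and $L=\log|G_B|$. By taking $\nu_0$ large, we may assume that $L$ is large. Choose $a,b\in G$ independently and uniformly, and set
\[
A=\tfrac14\big(\pi(a)+\pi(a)^{-1}+\pi(b)+\pi(b)^{-1}\big).
\]
Let $Q$ be the spectral projection of $A$ for $[1-\gamma,1]$, where $\gamma=10^{-3}$. We first show that
\begin{equation}
\label{eq_Q}
\E\,\Tr Q\le e^{-L/500}\dim\pi.
\end{equation}

Put $l=2\lceil L\rceil$ and $B'=\{j\in B:\nu(T_j)\ge L^{5/4}\}$. There are at most $L^{5/6}$ indices in $B\setminus B'$, and together they contribute at most $13L^{5/6}\log L\le L/2$ to $L$. For $j\in B'$ we have $l\le4\nu(T_j)^{4/5}$. For these $j$, the bound of Lemma \ref{lem_word} is $O(\nu(T_j)^{-1/5}\chi(1))$, which is at most $|T_j|^{-1/100}\chi(1)$. The coordinates of $(a,b)$ in different factors are independent, so
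\[
|\E\,\Tr\pi(w(a,b))|\le e^{-L/200}\dim\pi
\]
for every non-trivial reduced word $w$ of length at most $l$. By Kesten's bound \cite{Kes}, the proportion of the $4^l$ words of length $l$ that reduce to the empty word is at most $(3/4)^{l/2}$. Hence $\E\,\Tr A^l\le2e^{-L/200}\dim\pi$. Since $l$ is even, $\Tr Q\le(1-\gamma)^{-l}\Tr A^l$, and (\ref{eq_Q}) follows.

Now take $K=2500$ independent pairs $(a_i,b_i)$, with corresponding operators $A_i$ and $Q_i$. The law of $Q_i$ is invariant under conjugation by $\pi(G)$. By Schur's lemma $\E\,Q_i=\tau\cdot{\rm Id}$, and $\tau\le e^{-L/500}$ by (\ref{eq_Q}). Integrating out $Q_1,Q_2,\ldots$ in turn gives
\[
\E\,\Tr(Q_K\cdots Q_2Q_1Q_2\cdots Q_K)=\tau^K\dim\pi\le e^{-4L}.
\]
So $\|Q_1\cdots Q_K\|\ge1/2$ has probability at most $4|G_B|^{-4}$.

At most $|G_B|$ representations give the same set $B$. The probability that this event occurs for some $\pi$ is therefore at most
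\[
4\sum_{B\ne\emptyset}|G_B|^{-3}=4\Big(\prod_j(1+|T_j|^{-3})-1\Big).
\]
If the factors are ordered by increasing $\nu$, then $|T_j|\ge\max(\nu_0,j)$. So this probability is less than $1$ for large $\nu_0$.

Fix $S=(a_1,b_1,\ldots,a_K,b_K)$ such that $\|Q_1\cdots Q_K\|<1/2$ for every non-trivial irreducible $\pi$. For a vector $\f$ in such a representation,
\[
\gamma\|\f-Q_i\f\|^2\le\langle\f-A_i\f,\f\rangle=\tfrac14\big(\delta(a_i)^2+\delta(b_i)^2\big).
\]
Thus
\[
\tfrac12\|\f\|\le\|\f-Q_1\cdots Q_K\f\|\le\sum_i\|\f-Q_i\f\|\ll\EE(S)^{1/2}.\qedhere
\]
\end{proof}

\begin{cor}
\label{cor_R}
A product of pairwise non-isomorphic groups from $\RR$ is a $(C,c)$-expander.
\end{cor}

\begin{proof}
We split the product into three parts. The factors with $\nu(T)$ below a large constant form a group of bounded order. The remaining factors $PSL_2(p)$ with $p$ prime form a quotient of some $SL_2(\Z/n\Z)$. These groups are $(2,c)$-expanders by Selberg's theorem \cite{Sel}; see \cite[Chapter 4]{Lub}. Among the other factors, $O(x^{1/2}\log x)$ have $\nu(T)\le x$, so Theorem \ref{thm_sparse} applies to their product.
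\end{proof}

\section{An amplification theorem}
\label{sec_amp}

Let $F$ be a finite field, let $V$ and $\CC$ be finite-dimensional vector spaces over $F$, and let $\Omega\subset\CC$ be non-empty. We regard $V$ as the subgroup of constant functions in the additive group $V^\Omega$.

Suppose that a finite group $\Gamma$ contains $V^\Omega$ and a finite family of subgroups $M_\iota$, $\iota\in I$, that normalize $V^\Omega$. We require that conjugation by each $\mu\in M_\iota$ has the form
\[
(\mu\cdot f)(z)=\mu(z)f(z),\qquad f\in V^\Omega,\ z\in\Omega,
\]
with $\mu(z)\in GL(V)$. In this way $\mu$ defines an element of the vector space $\End(V)^\Omega$. By the {\em span} of $M_\iota$ we mean its linear span in that space. We make two assumptions.

\begin{itemize}
\item[(A1)] If a linear form on $\End(V)^\Omega$ is non-zero at some element of $M_\iota$, then it is non-zero at half or more of the elements of $M_\iota$.

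\item[(A2)] Let $\theta:V\to\CC$ be a non-zero linear map. Then for at least three quarters of the indices $\iota\in I$ there are $v,v'\in V$, a linear form $\lambda$ on $\CC$ and an element $\mu$ of the span of $M_\iota$ such that
\[
\lambda(\theta(v'))\ne0\qquad\text{and}\qquad\mu(z)v=\lambda(z)v'\quad\text{for all }z\in\Omega.
\]
\end{itemize}

\begin{thm}
\label{thm_amp}
Assume (A1) and (A2). Then for every vector in every unitary representation of $\Gamma$,
\[
\EE(V^\Omega)\ll\EE(V)+\frac1{|I|}\sum_{\iota\in I}\EE(M_\iota).
\]
\end{thm}

The implied constant does not depend on the dimension of $\CC$, and this is the source of the uniformity in $d$ in Theorem \ref{thm_main}.

Every function $\Omega\to V$ is the restriction of a polynomial map $\CC\to V$. For a non-zero linear form $\xi$ on $V^\Omega$, define its {\em depth} to be the least degree of a polynomial map $P$ with $\xi(P)\ne0$. Thus $\xi$ has depth $0$ exactly when it does not vanish on $V$. For $\mu\in M_\iota$ write $\xi\mu$ for the form $f\mapsto\xi(\mu\cdot f)$. We call $\xi$ {\em $\iota$-minimal} if no form in the orbit $\xi M_\iota$ has smaller depth.

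\begin{lem}
\label{lem_depth}
Let $\xi\ne0$.
\begin{itemize}
\item[$(i)$] For each $\iota$, the form $\xi\mu$ is $\iota$-minimal for at least half of the elements $\mu\in M_\iota$.
\item[$(ii)$] If $\xi$ has positive depth, then it is $\iota$-minimal for at most a quarter of the indices $\iota$.
\end{itemize}
\end{lem}

\begin{proof}
Let $t$ be the least depth in the orbit $\xi M_\iota$. There is a polynomial map $P$ of degree $t$ such that $\xi(\mu\cdot P)\ne0$ for some $\mu\in M_\iota$. This expression is linear in $\mu\in\End(V)^\Omega$. By (A1) it is non-zero for at least half of the elements $\mu\in M_\iota$, and for these $\xi\mu$ has depth $t$. This proves $(i)$.

Now let $\xi$ have depth $t\ge1$. Then $\xi$ is non-zero on some monomial of degree $t$ times a vector. So there is a scalar monomial $R$ of degree $t-1$ such that the bilinear form
\[
(\lambda,v)\mapsto\xi(\lambda Rv),\qquad\lambda\in\CC^*,\ v\in V,
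\]
is non-zero. Write this form as $\lambda(\theta(v))$, with a non-zero linear map $\theta:V\to\CC$. If $\iota,v,v',\lambda,\mu$ are as in (A2), then
\[
\xi(\mu\cdot Rv)=\xi(\lambda Rv')=\lambda(\theta(v'))\ne0.
\]
Since $\mu$ is in the span of $M_\iota$, we have $\xi(\mu'\cdot Rv)\ne0$ for some $\mu'\in M_\iota$. Then $\xi\mu'$ has depth at most $t-1$, so $\xi$ is not $\iota$-minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_amp}]
The projection $P_{V^\Omega}$ commutes with $V$ and with every $M_\iota$. Replacing $\f$ by $\f-P_{V^\Omega}\f$ does not change the left side and does not increase the right side. We may therefore assume that $P_{V^\Omega}\f=0$, and we have to bound $\|\f\|$.

Fix a non-trivial additive character $\psi$ of $F$. The characters of $V^\Omega$ are the functions $\psi\circ\xi$, where $\xi$ runs over the linear forms. The representation is the orthogonal sum of the corresponding eigenspaces, and $\mu\in M_\iota$ maps the eigenspace of $\xi$ to that of $\xi\mu^{-1}$. Let $\Pi_\iota$ be the projection to the sum of the eigenspaces of the non-zero $\iota$-minimal forms. By Lemma \ref{lem_depth}$(i)$,
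\[
\frac1{|M_\iota|}\sum_{\mu\in M_\iota}\mu^{-1}\Pi_\iota\mu\ge\frac12({\rm Id}-P_{V^\Omega}).
\]
We evaluate this on $\f_\iota=P_{M_\iota}\f$, which is fixed by $M_\iota$ and killed by $P_{V^\Omega}$, and get $\|\f_\iota\|\le\sqrt2\,\|\Pi_\iota\f_\iota\|$. Hence
\begin{equation}
\label{eq_one}
\|\f\|\le\sqrt2\,\|\Pi_\iota\f\|+(1+\sqrt2)\|\f-\f_\iota\|.
\end{equation}

The projection to the sum of the eigenspaces of depth $0$ is ${\rm Id}-P_V$. So Lemma \ref{lem_depth}$(ii)$ gives
\[
\frac1{|I|}\sum_\iota\|\Pi_\iota\f\|^2\le\frac14\|\f\|^2+\|\f-P_V\f\|^2.
\]
Taking the quadratic mean of (\ref{eq_one}) over $\iota$, we obtain
\[
\|\f\|\le\frac1{\sqrt2}\|\f\|+\sqrt2\,\|\f-P_V\f\|
+(1+\sqrt2)\Big(\frac1{|I|}\sum_\iota\|\f-\f_\iota\|^2\Big)^{1/2}.
\]
The first term on the right can be absorbed, and (\ref{eq_energy}) completes the proof.
\end{proof}

\section{(A1)--(A2) for the finite simple groups}
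\label{sec_simple}

In this section we prove Theorem \ref{thm_power}. Fix a large absolute constant $M_0$ and call a simple group {\em small} if its order is at most $M_0$. By the classification, every other simple group is of one of the following types. The rank is that of the ambient algebraic group.
\begin{itemize}
\item[(I)] A group in $\RR$.
\item[(II)] A group of Lie type of rank less than $30$ that is not in $\RR$.
\item[(III)] A classical group of rank at least $30$.
\item[(IV)] An alternating group.
\end{itemize}

Call $u\in T$ {\em large} if its conjugacy class has at least $|T|^{c_0}$ elements, where $c_0>0$ is a sufficiently small absolute constant. By Liebeck and Shalev \cite[Theorem 1.1]{LiSh}, there is an absolute constant $r$ such that
\begin{equation}
\label{eq_cover}
\text{if $u$ is large, every element of $T$ is a product of exactly $r$ conjugates of $u$.}
\end{equation}
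If $T$ is small or of type (I) or (II), then every $u\ne1$ is large. Indeed, $T$ acts non-trivially on the class of $u$, and its non-trivial representations have dimension at least $|T|^c$ by \cite{LaSe}.

We need three simple lemmas.

\begin{lem}
\label{lem_large}
Let $W<T$ contain a large element, and let $\f$ be a vector in a non-trivial irreducible representation of $T^\Omega$. Then
\[
\|\f\|^2\ll\EE(\Delta)+\EE(W^\Omega).
\]
In particular, if $V<T$ contains a large element and the subgroups $M_\iota<T^\Omega$ satisfy (A1) and (A2), then
\begin{equation}
\label{eq_key}
\|\f\|^2\ll\EE(\Delta)+\frac1{|I|}\sum_\iota\EE(M_\iota).
\end{equation}
\end{lem}

\begin{proof}
Choose $z\in\Omega$ such that the direct factor $T_z$ acts non-trivially. Then $\EE(T_z)=2\|\f\|^2$. By (\ref{eq_cover}), every element of $T_z$ is a product of $r$ elements $aua^{-1}$, with $a\in\Delta$ and $u\in T_z\cap W^\Omega$. The first claim follows from (\ref{eq_energy}). The second follows from the first and Theorem \ref{thm_amp}, since $V<\Delta$.
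\end{proof}

\begin{lem}
\label{lem_center}
If $H$ is perfect and $H/Z(H)$ is a $(k,\e)$-expander, then $H$ is a $(k,\e/8)$-expander.
\end{lem}

\begin{proof}
Lift an expanding tuple arbitrarily to a tuple $S$ in $H$. Let $\f$ be a unit vector in a non-trivial irreducible representation $\pi$. The center acts trivially on $\pi\otimes\bar\pi$. The invariant part of $\f\otimes\bar\f$ has squared norm $1/\dim\pi$, and this is at most $1/2$ because $H$ is perfect. An element $s$ moves $\f\otimes\bar\f$ by at most $2\delta(s)$. Hence $4\EE(S)\ge\e/2$.
\end{proof}

The third lemma is the Gilbert--Varshamov bound.

\begin{lem}
\label{lem_code}
Let $A$ be a finite vector space over $F$ with $|A|\ge2^{20}$, and let $N\ge1$. There is a subspace $\CC\subset A^N$ with $|\CC|\ge|A|^{N/20}$ in which every non-zero element has at least $9N/10$ non-zero coordinates.
\end{lem}

\begin{proof}
Let $B$ be the set of words with fewer than $9N/10$ non-zero coordinates. It is closed under multiplication by scalars, and $|B|\le2^N|A|^{9N/10}\le|A|^{19N/20}$. If $\CC$ is a maximal subspace with $\CC\cap B=\{0\}$, then $\CC+B=A^N$.
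\end{proof}

In each case below we find a set $\Omega$ with $|\Omega|\ge|T|^d$ such that $T^\Omega$ is a $(Cd,c)$-expander. This suffices, as $T^m$ is a quotient of $T^\Omega$.

\subsection{Groups of bounded rank}
\label{sec_bounded}

Suppose first that $T$ is small or of type (I). Then $T$ has a subgroup $V\rtimes D$, where $V$ is the additive group of a field $F$ of bounded order and $D$ is a non-trivial subgroup of $F^*$ acting by multiplication. We can take $\Alt(4)$ in $PSL_2(q)$ for odd $q$, $\Sym(3)$ in $PSL_2(q)$ for even $q$, and the dihedral group of order $10$ in $Sz(q)$. A small group contains a dihedral group of order $2p$ for some odd prime $p$, by the Baer--Suzuki theorem.

Next we choose an $F$-vector space $A$ such that $|A|\ge\max(2^{20},|T|^c)$ and $T^A$ is a $(C,c)$-expander. If $T$ is small, take $A=F^{20}$; then $T^A$ has bounded order. Otherwise take $A$ as large as possible subject to $|A|\le\nu(T)^{2/3}$, and apply Theorem \ref{thm_sparse}.

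Let $\Omega=\CC\subset A^N$ be given by Lemma \ref{lem_code}, where $N=O(d)$ is large enough that $|\CC|\ge|T|^d$. For $1\le i\le N$, consider the homomorphism $T^A\to T^\Omega$ that sends $f$ to the function $z\mapsto f(z_i)$. Let $L_i$ be its image and let $M_i$ be the image of $D^A$. Let $S$ be the concatenation of the $N$ images of an expanding tuple of $T^A$. It has length $O(d)$. Since $L_i$ contains both $\Delta$ and $M_i$,
\[
\EE(\Delta)+\frac1N\sum_i\EE(M_i)\ll\frac1N\sum_i\EE(L_i)\ll\EE(S).
\]
In view of (\ref{eq_key}), it remains to check the assumptions.

A linear form restricted to $M_i$ can be written as $f\mapsto\sum_{y\in A}\alpha_yf(y)$ for $f\in D^A$. Suppose $\alpha_y\ne0$. Once the other values of $f$ are fixed, at most one of the $|D|\ge2$ choices for $f(y)$ makes the sum vanish. This gives (A1).

Two elements of $D^A$ can differ at a single prescribed point, so the span of $M_i$ contains every $F$-valued function of $z_i$. Given $\theta\ne0$, take $v=v'$ with $\theta(v)\ne0$. For at least $9N/10$ indices $i$, the $i$th coordinate of $\theta(v)$ is non-zero. For such an $i$, there is a linear form $\lambda$ that depends only on $z_i$ and has $\lambda(\theta(v))\ne0$. Then $\mu=\lambda$ satisfies (A2). This proves Theorem \ref{thm_power} for small groups and for type (I).

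Now let $T$ be of type (II). It has a subgroup $H$ isomorphic to $SL_2(q)$ or $PSL_2(q)$ with $|T|\le q^C$; see for example \cite{LNS}. As $T$ is not small, $q\ge4$. Let $|\Omega|=|T|^d$, which is at most $|PSL_2(q)|^{Cd}$. By the case already proved and Lemma \ref{lem_center}, $H^\Omega$ is a $(Cd,c)$-expander. The group $\Delta$ is a $(C,c)$-expander by (\ref{eq_KLN}). We repeat the two tuples to equal length, concatenate them and apply Lemma \ref{lem_large} with $W=H$.

\subsection{Classical groups of large rank}
\label{sec_classical}

Let $T$ be a classical group of rank $\rho\ge30$ over $\F_q$. (For unitary groups the natural module is over $\F_{q^2}$.) Put $s=\lfloor\rho/6\rfloor\ge5$. A Levi subgroup provides a homomorphism $SL_{3s}(q)\to T$ with central kernel, which we suppress in the notation. We have $|T|\le q^{Cs^2}$.

Let $F=\F_q$ and let $A$ be the space of $s\times s$ matrices over $F$. We place $SL_{2s}(q)$ in the upper left corner of $SL_{3s}(q)$. Let $V$ be the space of $2s\times s$ matrices, embedded in $T$ by the first of the formulas
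\[
v\mapsto\begin{pmatrix}1_{2s}&v\\0&1_s\end{pmatrix},
\qquad
e(X)=\begin{pmatrix}1_s&X\\0&1_s\end{pmatrix}\in SL_{2s}(q)\quad(X\in A).
\]
Conjugation by $g\in SL_{2s}(q)$ acts on $V$ as $v\mapsto gv$. The elements $e(X)$ with $X\in SL_s(q)$ are distinct and conjugate in $T$, so $e(1_s)$ is large. For the same reason $V$ contains a large element.

Let $\Omega=\CC\subset A^N$ be given by Lemma \ref{lem_code}, with $N=O(d)$ and $|\CC|\ge|T|^d$. Define $h_i\in T^\Omega$ by $h_i(z)=e(z_i)$. For $1\le i\le N$ and $g\in SL_{2s}(q)$, put
\[
M_{i,g}=\{z\mapsto g\,e(az_i)\,g^{-1}:a\in A\}.
\]
This is a homomorphic image of the additive group $A$. If $a$ is invertible, then $z\mapsto e(az_i)$ is the conjugate of $h_i$ by the constant ${\rm diag}(a,1_s,a^{-1})$. Every $a\in A$ is a sum of two invertible matrices \cite{Zel}. Hence
\[
\EE(M_{i,g})\ll\delta(h_i)^2+\EE(\Delta).
\]
Let $S$ consist of $h_1,\ldots,h_N$ and $N$ copies of an expanding tuple of $\Delta$, given by (\ref{eq_KLN}). Then the right side of (\ref{eq_key}) is $O(\EE(S))$, and again we only have to check the assumptions.

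A linear form restricted to $M_{i,g}$ is an affine function of $a\in A$, so (A1) holds.

For (A2), let $\theta\ne0$. There is a column such that $\theta$ is non-zero on the subspace $V_0\cong F^{2s}$ of matrices supported in that column. Let $f_1,\ldots,f_{2s}$ be the standard basis of $V_0$, and fix $v_0\in V_0$ with $\theta(v_0)\ne0$. For at least $9N/10$ indices $i$, the $i$th coordinate of $\theta(v_0)$ has a non-zero entry, say in position $(k,l)$. Put $\lambda(z)=(z_i)_{kl}$.

The form $\lambda\circ\theta$ is non-zero on $V_0$. For uniformly random $g$, the form $\lambda\circ\theta\circ g$ is uniformly distributed among the non-zero forms on $V_0$. So with probability at least $1-2^{-s}$ there is $j\le s$ such that $\lambda(\theta(gf_j))\ne0$. Let $a$ be the matrix with a single entry $1$ in position $(j,k)$, and set
\[
\mu(z)=g\,(e(az_i)-1)\,g^{-1},\qquad v=gf_{s+l},\qquad v'=gf_j.
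\]
Then $\mu$ is in the span of $M_{i,g}$ and $\mu(z)v=\lambda(z)v'$. The proportion of pairs $(i,g)$ for which this works is at least $\frac9{10}\cdot\frac{31}{32}>\frac34$.

\subsection{Alternating groups}
\label{sec_alt}

Let $T=\Alt(n)$ with $n$ large. Let $F=\F_4$, and let $A$ be the largest $F$-vector space with $|A|\le n^{1/4}$. Let $K$ be the largest multiple of $|A|$ with $4K\le n$, so that $4K\ge n/2$. Write $[K]=\{1,\ldots,K\}$.

Permuting blocks of size $4$ is an even permutation, so $T$ contains $\Alt(4)\wr\Sym(K)$. Since $\Alt(4)=F\rtimes F^*$, this group contains $V=F^K$. The group $D=(F^*)^K$ acts on $V$ diagonally, and $\Sym(K)$ permutes the coordinates. The group $V$ contains an involution that moves $4K$ points. Its class in $T$ has at least $\frac12\cdot1\cdot3\cdots(4K-1)$ elements, so it is large.

Fix a map $\beta:[K]\to A$ whose fibers have equal size. Call a word in $A^K$ {\em balanced} if it is a rearrangement of $\beta$. The number of balanced words is the largest of at most $(K+1)^{|A|}$ multinomial coefficients whose sum is $|A|^K$. It is therefore at least $|A|^{39K/40}$.

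Apply Lemma \ref{lem_code} with length $NK$, and write the elements of $\CC\subset A^{NK}$ as arrays $(z_{t,i})$ with $1\le t\le N$ and $i\in[K]$. By averaging, there is $z^0\in A^{NK}$ such that the set
\[
\Omega=\{z\in\CC:\text{all $N$ rows of $z^0+z$ are balanced}\}
\]
has at least $|\CC||A|^{-NK/40}\ge|A|^{NK/40}$ elements. As $K\log|A|\gg n\log n$, we can take $N=O(d)$ and have $|\Omega|\ge|T|^d$.

For $z\in\Omega$ and $t\le N$, choose $h_t(z)\in\Sym(K)$ such that
\begin{equation}
\label{eq_store}
\beta\big(h_t(z)^{-1}(i)\big)=z^0_{t,i}+z_{t,i}\qquad\text{for all }i\in[K].
\end{equation}
This defines $h_t\in T^\Omega$. We regard $D$ and $\Sym(K)$ as subgroups of $\Delta$ and put
\[
M_{t,\sigma}=\sigma h_tDh_t^{-1}\sigma^{-1}\qquad\text{for }t\le N,\ \sigma\in\Sym(K).
\]
Then $\EE(M_{t,\sigma})\ll\delta(h_t)^2+\EE(\Delta)$. We form $S$ from $h_1,\ldots,h_N$ and $N$ copies of an expanding tuple of $\Delta$. As before, it remains to check (A1) and (A2).

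For a function $f:[K]\to F$, let $\mu_f(z)\in\End(V)$ be the diagonal map that multiplies the coordinate $\sigma(i)$ by $f(h_t(z)^{-1}(i))$. The group $M_{t,\sigma}$ consists of the elements $\mu_f$ with $f\in D$, and its span consists of all the $\mu_f$. Since $\mu_f$ is linear in $f$, (A1) follows as in section \ref{sec_bounded}.

Let $\theta\ne0$. Choose $v=v'\in V$ supported in a single coordinate $i_0$ with $\theta(v)\ne0$. For uniformly random $(t,\sigma)$, put $i=\sigma^{-1}(i_0)$. The pair $(t,i)$ is uniformly distributed, so $\theta(v)_{t,i}\ne0$ with probability at least $9/10$. In this case pick a linear form $\lambda_0$ on $A$ with $\lambda_0(\theta(v)_{t,i})\ne0$, and set
\[
\lambda(z)=\lambda_0(z_{t,i}),\qquad f(y)=\lambda_0\big(\beta(y)-z^0_{t,i}\big).
\]
By (\ref{eq_store}), $\mu_f(z)v=\lambda(z)v$ for all $z\in\Omega$. This is (A2), and the proof of Theorem \ref{thm_power} is complete.

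\section{Proof of Theorem \ref{thm_main}}
\label{sec_proof}

The following lemma lets us use the same generators for all the factors at once. Its constants do not depend on the number of factors.

\begin{lem}
\label{lem_glue}
Let $G=\prod_\alpha G_\alpha$ be a finite direct product, let $H_\alpha<G_\alpha$, and put $H=\prod_\alpha H_\alpha$. Suppose that $H$ and all the $G_\alpha$ are $(k,\e)$-expanders. Suppose also that every element of $G_\alpha$ is a product of $r$ elements, each of which lies in a conjugate of $H_\alpha$. Then $G$ is an $((r+1)k,\e')$-expander, where $\e'>0$ depends only on $r$ and $\e$.
\end{lem}

\begin{proof}
Take $\e/2$-expanding tuples $S_0$ in $H$ and $S_\alpha=(s_{\alpha,1},\ldots,s_{\alpha,k})$ in $G_\alpha$, all of length $k$. Write
\[
s_{\alpha,i}=\prod_{l=1}^rx_{\alpha,i,l}\,h_{\alpha,i,l}\,x_{\alpha,i,l}^{-1},
\qquad x_{\alpha,i,l}\in G_\alpha,\ h_{\alpha,i,l}\in H_\alpha.
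\]
Put $x_{i,l}=(x_{\alpha,i,l})_\alpha\in G$, and let $S$ consist of $S_0$ and the $rk$ elements $x_{i,l}$.

We view $G_\alpha$ as a subgroup of $G$. Conjugation by $x_{i,l}$ acts on it in the same way as conjugation by $x_{\alpha,i,l}$. By (\ref{eq_energy}),
\[
\delta(s_{\alpha,i})\le\sum_{l=1}^r\Big(2\delta(x_{i,l})+\sqrt{2\EE(H)}\Big).
\]
Since $\EE(H)\le4\EE(S_0)/\e$, we get $\EE(S_\alpha)\ll_{r,\e}\EE(S)$ for every $\alpha$. In a non-trivial irreducible representation of $G$, some $G_\alpha$ has no invariant vector. For this $\alpha$ we have $\e\|\f\|^2/2\le\EE(S_\alpha)$.
\end{proof}

\begin{prp}
\label{prp_reduce}
Let $T_1,\ldots,T_n$ be simple groups whose product is a $(C,c)$-expander, and let $1\le m_j\le|T_j|^d$. Then $\prod_jT_j^{m_j}$ is a $(C'd,c')$-expander, where $C'$ and $c'>0$ depend only on $C$ and $c$.
\end{prp}

\begin{proof}
Apply Lemma \ref{lem_glue} with $G_j=T_j^{m_j}$ and with $H_j$ the diagonal subgroup. The groups $G_j$ are expanders by Theorem \ref{thm_power}. We saw in section \ref{sec_simple} that every simple group has a large element $u$. Applying (\ref{eq_cover}) in each coordinate shows that every element of $G_j$ is a product of $r$ conjugates of $(u,\ldots,u)\in H_j$.
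\end{proof}

Together with Corollary \ref{cor_R} and Lemma \ref{lem_center}, this proves Theorem \ref{thm_main} when all the simple factors belong to $\RR$. We use this case to handle the general one.

\begin{prp}
\label{prp_distinct}
A product of pairwise non-isomorphic simple groups is a $(C,c)$-expander.
\end{prp}

\begin{proof}
The small factors form a group of bounded order, so we may assume that there are none. In each factor $T$ we choose a perfect subgroup $H_T$ that contains a large element of $T$ and has $H_T/Z(H_T)\in\RR$.
\begin{itemize}
\item In type (I), take $H_T=T$.
\item In type (II), take the subgroup $H$ of section \ref{sec_bounded}.
\item In type (III), take the image of $SL_2(q^s)<SL_{2s}(q)$, in the notation of section \ref{sec_classical}. It contains $e(1_s)$.
\item In type (IV), use Bertrand's postulate to find a prime $p$ with $n/2\le p+1\le n$, and take $PSL_2(p)$ acting on the projective line. It contains a $p$-cycle, which is large in $\Alt(n)$.
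\end{itemize}
A given $L\in\RR$ occurs as $H_T/Z(H_T)$ for at most $|L|^C$ groups $T$. Indeed, the field size and the rank of $T$, or its degree if $T$ is alternating, are at most $|L|^C$.

By the case of Theorem \ref{thm_main} just proved, $\prod_TH_T$ is a $(C,c)$-expander. Each $T$ is a $(C,c)$-expander by (\ref{eq_KLN}). The covering hypothesis of Lemma \ref{lem_glue} holds by (\ref{eq_cover}), and that lemma gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Write $G/Z(G)=\prod_jT_j^{m_j}$ with pairwise non-isomorphic $T_j$. By Propositions \ref{prp_distinct} and \ref{prp_reduce}, this group is a $(Cd,c)$-expander. By Lemma \ref{lem_center}, so is $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_field}]
The group $SL_n(\OO_K/I)$ is the product of the quasi-simple groups $SL_n(\OO_K/P)$ over the prime ideals $P$ dividing $I$. At most $[K:\Q]$ prime ideals have the same norm. So each simple factor modulo the center occurs at most $[K:\Q]$ times, and it has order at least $2^{cn^2}$. Theorem \ref{thm_main} applies with $d\ll1+n^{-2}\log[K:\Q]$.
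\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_prof}]
Each simple group $T$ occurs at most $|T|^d$ times in $G$. Fix $k=Cd$ and $\e$ so that every finite subproduct has an $\e$-expanding tuple of length exactly $k$. The tuples in $G^k$ whose projection to a given finite subproduct is $\e$-expanding form a non-empty closed set. These sets have the finite intersection property, so some tuple lies in all of them.

The functions of integral zero that factor through a finite subproduct are dense among all functions of integral zero in $L^2(G)$. Hence this tuple satisfies (\ref{eq_def}) for all of them. A spectral gap implies uniqueness of the invariant mean by \cite{Ros}; see also \cite[Chapter 3]{Lub}.
\end{proof}

\end{document}
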